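\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Qb{\overline{\mathbb{Q}}}
\def\ep{\varepsilon}
\def\La{\Lambda}
\def\la{\lambda}
\def\ph{\varphi}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\M{\mathcal{M}}
\def\K{\mathcal{K}}
\def\Rr{\mathcal{R}}
\def\Oo{\mathcal{O}}
\def\A{\mathbb{A}}
\def\N{\mathcal{N}}
\def\X{\mathcal{X}}
\def\tr{\operatorname{tr}}
\def\st#1{\medskip\noindent{\bf #1}}
\def\pf{\smallskip\noindent{\it Proof.} }
\def\qed{\hfill{\bf QED}\medskip}
\begin{document}

\centerline{\LARGE Self-dual Baxter equations and}
\bigskip
\centerline{\LARGE algebraicity of deformed periods.}
\vskip 1.2cm
\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.}
At real quadratic coupling a Baxter equation can be equivalent to its dual. The deformed period matrix then becomes an operator. We prove that for irreducible systems of rank two or three, suitably normalized, its eigenvalues are algebraic, and so are the multipliers of the solution at all torsion points. No integral formula for the solution is assumed. As an application, at every quadratic irrational flux the Hofstadter spectrum has an algebraic scaling factor at each energy whose integrated density of states lies in the quadratic field.

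\section{Introduction.}

The spectrum of an integrable model of type $U_q(sl_2(\R))$ is governed by an entire function which solves two Baxter equations at once \cite{Z,S}:
\begin{align}
\mathcal Q(\zeta+i\gamma)+\mathcal Q(\zeta-i\gamma)&=t(e^{2\zeta})\,\mathcal Q(\zeta),\nonumber\\
\mathcal Q(\zeta+i\pi)+\mathcal Q(\zeta-i\pi)&=T(e^{2\pi\zeta/\gamma})\,\mathcal Q(\zeta).\label{bax}
\end{align}
Smirnov \cite{S} built deformed Abelian differentials from the first equation and cycles from the second, and proved the Riemann bilinear relation for their periods. Classical periods acquire arithmetic meaning for curves with complex multiplication. The deformed theory has a special case of its own. If $\gamma/\pi$ is a real quadratic number, the second equation may be equivalent to the first. Cycles are then identified with differentials, and one can ask for the eigenvalues of the period matrix.

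Let us fix the setting. Put $e(x)=e^{2\pi ix}$. Let $\tau$ be a real quadratic irrational and
$$K=\mathbb{Q}(\tau),\qquad \La=\Z+\tau\Z,\qquad q=e(\tau),\qquad z=e(x).$$
A prime denotes conjugation in $K$. Changing the sign of $\tau$, we assume $\tau>\tau'$. Fix a unit $\ep>1$ with $\ep\ep'=1$ and $\ep\La=\La$. We study $q$-difference systems $f(x+\tau)=L(z)f(x)$ which are equivalent to themselves under $x\mapsto\ep x$, by means of an entire matrix $U(x)$. For example, if $\tau=\ep$ and $L=\left(\begin{smallmatrix}t(z)&-1\\1&0\end{smallmatrix}\right)$, the entry $U_{12}$ solves (\ref{bax}) with $\zeta=\pi ix$, $\gamma=\pi/\ep$ and $T=t$. The product of $U$ along a periodic orbit of $\ep$ in $\C/\La$ is called a multiplier.

For $L=1-z$ the function $U$ is the modular quantum dilogarithm, and its multipliers give the Stark--Shintani invariants of $K$ \cite{Ko}. Radchenko and Wheeler \cite{RW} have recently proved that they are algebraic. Garoufalidis, Radchenko and Wheeler \cite{GRW} study the matrix-valued cocycles which come from state integrals, and state an algebraicity conjecture for traces of quantum modular cocycles. A Baxter equation of positive genus has accessory parameters. Self-duality is a transcendental condition on them, and no integral formula for $U$ is available. Our first result, Theorem 1, is that {\it for an irreducible system of rank two or three, after one normalization, all multipliers and the period matrices have algebraic eigenvalues}.

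Such systems control the spectrum of Harper's equation
\begin{align}
f_{n+1}+f_{n-1}+2\cos 2\pi(x+n\tau)\,f_n=Ef_n ,\label{harper}
\end{align}
which is the Baxter equation with $t(z)=E-z-z^{-1}$. Abanov, Talstra and Wiegmann \cite{ATW} asked whether the scaling dimensions of this spectrum can be found analytically. For the golden mean, Koch and Koci\'c \cite{K,KK} computed two scaling factors, $30.79\ldots$ at the edge and $196.29\ldots$ at the centre, and conjectured that they are roots of explicit quartics. Our second result, Theorem 2, shows that algebraicity is the general rule. Let $\N$ be the integrated density of states. {\it For every quadratic $\tau$ and every $E$ in the spectrum with $\N(E)\in K$ there is an algebraic number $\mu$ such that}
$$\N(E+\eta)-\N(E-\eta)=\eta^{\log\ep/\log\mu+o(1)},\qquad\eta\to+0 .$$
These energies are dense in the spectrum.

The proof of Theorem 1 treats the period matrix as a Frobenius operator. It satisfies a trace formula, which we obtain by Ruelle's method \cite{R}, and the Riemann bilinear relation is its functional equation. We then twist by all systems of rank one. This plan is borrowed from the theory of $L$-functions over function fields \cite{D} and from the converse theorems for $GL_2$ and $GL_3$ \cite{JPS}, and like the latter it stops at rank three. The theorem of \cite{RW} is an input, and valuations are used there too. We obtain no closed formula for $\mu$, and we do not prove that our numbers are units.

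\section{Systems with real multiplication.}

In this section we give the definitions and describe rank one. Let $\Gamma$ be the group generated by the translations $T_\la$, $\la\in\La$, and by $\ph:x\mapsto\ep x$. The {\it ends} are $\operatorname{Im}x\to\pm\infty$, that is $z=0,\infty$. For $c\in e(K)$ Liouville's inequality gives
\begin{align}
|cq^n-1|\ge \text{const}/(1+|n|)\quad\text{unless}\quad cq^n=1 .\label{dio}
\end{align}

\st{Definition 1.} A {\it system} of rank $r$ is a collection of invertible $r\times r$ matrices $U_g(x)$, $g\in\Gamma$, meromorphic on $\C$, with
$$U_{gh}(x)=U_g(hx)U_h(x),\qquad U_{T_1}=1 .$$
We write $U_{T_\tau}=L(z)$. The group acts on vector functions, called sections, by $(gf)(gx)=U_g(x)f(x)$.

\medskip
Tensor products, duals and gauge transformations have the usual meaning. We may also multiply $U_\ph$ by a constant.

\st{Definition 2.} A {\it Baxter system} is a system with $L\in GL_r(\C[z,z^{-1}])$ and $U_\ph^{\pm1}$ entire, such that at each end a gauge transformation meromorphic in $z^{\pm1}$ makes $L$ diagonal with entries $cz^m$, $c\in e(K)$, $m\in\Z$. It is {\it irreducible} if $\C(z)^r$ has no proper non-zero $T_\tau$-invariant subspace.

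\medskip
For a $2\times2$ matrix whose eigenvalues have different orders at an end, the invariant lines are found by contraction, and the diagonal entries are reduced to monomials by (\ref{dio}). The condition then concerns only the leading coefficients.

A {\it prime} $\p$ is a finite orbit of multiplication by $\ep$ in $\C/\La$. The primes fill $K/\La$. A {\it divisor} $D$ is a finite sum of primes, and $|D|$ is its number of points. The sum $\Sigma D$ of these points lies in the finite group $G$ of fixed points.

The basic system $S$ of rank one is
$$U_g(x)=\frac{\psi(gx)}{\psi(x)},\qquad \psi(x)=\exp\sum_{n\ge1}\frac{z^n}{n(1-q^n)},\qquad \operatorname{Im}x>0 .$$
Here $L=1-z$, and $U_{\ph^{-1}}$ is the modular quantum dilogarithm, denoted $\Phi_{\gamma,0,0}(x;\tau)$ in \cite{RW}. We use two facts from that paper.

First (\cite{RW}, \S2.2), the $U_g$ continue meromorphically to $\C$, and
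\begin{align}
\operatorname{ord}_pU_g=P(p)-P(gp),\label{P}
\end{align}
where $P=1$ at the points $m+k\tau\in\La$ with $k\le0$, and $P=0$ elsewhere. We call $P$ the {\it pole function} of $S$. To $S^{-1}$ we give the pole function equal to $1$ at the points with $k\ge1$. It also satisfies (\ref{P}).

Second (\cite{RW}, Theorem 1), if $g\neq1$ fixes $x$, then $U_g(x)$ is algebraic. For $x\in\La$ this value is a root of unity times a power of $\sqrt\ep$.

For a divisor $Y=\{y_i\}$ put $S_Y=\bigotimes S(x-y_i)$. Here $\ph$ maps the factor $i$ to a factor $j$ with $\ep y_i-y_j\in\La$, through the element $x\mapsto\ep x+\ep y_i-y_j$ of $\Gamma$. The gauge factor $(1-z)/z$ turns $S(x)\otimes S(-x)$ into a system $\Theta$ with $L=-z$. By (\ref{P}) it is a Baxter system. For $a\in G$ put $\Theta_a=\Theta(x-a)$.

\st{Definition 3.} A {\it twist} is a product $N=S_Y\otimes S_{Y'}^{-1}\otimes\Theta^{j-1}\otimes\Theta_a$, with $U_\ph$ possibly multiplied by an algebraic constant. Its pole function $P$ is the sum of those of the factors $S^{\pm1}$, with no cancellation. Its degree $d(N)$ is the number of poles of its $L$ on the Riemann sphere, again with no cancellation between $Y$ and $Y'$. It is {\it reduced} if $Y$ and $Y'$ are disjoint.

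\st{Definition 4.} Let $V=M\otimes N$ with $M$ a Baxter system and $N$ a twist. Let $x$ represent a point of a prime $\p$ with $|\p|=n$, and let $g=T_\la\ph^n$ fix $x$. The {\it multiplier} is
$$F_\p(V)=\ep^{nP(x)}U_g(x).$$

By (\ref{P}) it is finite and invertible. Its conjugacy class does not depend on $x$. In rank one we write $N(D)$ for the product of the multipliers over the primes of $D$. The number $S_Y(D)$ is a product of multipliers of $S$ over the cycles of $\ep$ on $D\times Y$. So all multipliers of twists are algebraic. For the same reason we have {\it reciprocity}: $S_Y(D)$ is also the multiplier on $Y$ of the system $\bigotimes_{x\in D}S(x-y)$ in the variable $y$. The same holds for $S^{-1}$ and $\Theta$.

The $\Gamma$-invariant sections $\psi(x)$ and $\psi(-x)$ show that
\begin{align}
S\simeq1\ \text{ near }z=0,\qquad S\simeq\Theta\ \text{ near }z=\infty.\label{ends}
\end{align}
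Thus near an end a twist is, up to an algebraic constant, a product of translates of $\Theta^{\pm1}$. A $\La$-invariant section of such a product is a power of $z$, and $\ph$ multiplies it by the multiplier at $x=0$. Hence {\it the eigenvalue of $\ph$ on a $\La$-invariant section of a twist at an end is algebraic}.

\st{Lemma 1.} {\it Every system of rank one is gauge equivalent to a twist with $U_\ph$ multiplied by a constant $\kappa\in\C^*$.}

\pf For an orbit $o=p+\La$ let $n(o)$ be the sum of the orders of $L$ over $o/\Z$. Choose an integer function $P$ on $o$ satisfying (\ref{P}) for translations. Then $P(p+m+k\tau)$ is constant for $k\ll0$ and for $k\gg0$, and the two constants differ by $n(o)$. For bounded $\la=m+k\tau$ the limit $k\to\pm\infty$ means $\la'\to\mp\infty$, which is preserved by $\ep$. Moreover $U_\ph$ has finitely many zeros and poles in a bounded set. Hence $n(\ep o)=n(o)$.

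Only finitely many orbits with $n(o)\ne0$ meet the strip $|\operatorname{Im}x|\le1$, and $\ep^{-1}$ eventually brings every orbit there. So these orbits form finitely many primes. After division by some $S_Y\otimes S_{Y'}^{-1}$, all $n(o)$ vanish. A gauge transformation then removes the zeros and poles of $L$, and by (\ref{dio}) another one makes $L$ a monomial. Dividing by a power of $\Theta$ we get $L=e(-a)$.

Now $d\log U_\ph$ is $\La$-periodic, so $U_\ph=\kappa e(bx)$. The cocycle relations with $T_1$ and $T_\tau$ give $(\ep-1)a\in\La$. So the system is $\Theta_a\otimes\Theta^{-1}$ up to a constant.\qed

We call a Baxter system $M$ {\it normalized} if $\det M$ has algebraic multipliers. By Lemma 1 this is achieved by multiplying $U_\ph$ by a constant. It holds whenever all $U_g$ are unimodular.

\section{Deformed Abelian differentials.}

In this section we define the periods and reduce the differentials to rational ones. Let $V=M\otimes N$, and let $\M$ be the $\Gamma$-module of meromorphic sections whose poles are bounded by $P$.

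\st{Definition 5.} Put $H^i(V)=H^i(\La,\M)$. The {\it period matrix} is the action of $\ph$ on $H^1(V)$, given on cocycles by $(\ph a)_\la=\ph(a_{\la/\ep})$.

\medskip
Put $\delta=T_\tau-1$, and let $\Rr\subset\M$ consist of the rational functions of $z$. The next lemma identifies $H^1(V)$ with $\Rr/\delta\Rr$, that is, with differentials modulo exact forms. Exchanging the two generators of $\La$ gives the description by the dual equation, and $\ph$ compares such descriptions. This replaces the regularized integrals of \cite{S}, which concern the symmetric square of (\ref{bax}).

The action of $\ph$ plays no role in the following two lemmas. So the points $y_i$ of $Y,Y'$ may be any complex numbers, provided that the diagonal entries at the ends which are constant in $z$ lie in $e(K)$.

\st{Lemma 2.} {\it The spaces $H^0(V)$ and $H^1(V)$ are the kernel and cokernel of $\delta$ on $\Rr$, and $H^2(V)=0$. They do not change if $\C$ is replaced by a wide horizontal strip. Moreover
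\begin{align}
\dim H^1-\dim H^0=r|Y'|+\nu,\label{index}
\end{align}
where $\nu$ is the total order of the poles of the diagonal entries at the two ends.}

\pf The equation $T_1g-g=f$ is solvable in $\M$. Indeed, on a vertical strip we clear the poles by a polynomial in $z$, solve a Cousin problem on $\C^*$, and extend the solution by the equation. So the cohomology is that of $\delta$ on periodic sections.

At an end $\delta$ splits into operators $f(z)\mapsto cz^mf(z/q)-f(z)$. For $m\ne0$ such an operator is inverted by a geometric series. For $m=0$ it is diagonal on powers of $z$, and (\ref{dio}) applies. Hence it has the same kernel and cokernel on formal Laurent series, on meromorphic functions in a small disc, and on holomorphic functions in a punctured disc or annulus. It follows that $\delta$ is bijective on the periodic sections modulo $\Rr$, on $\C$ or on a strip.

Define a finite-dimensional space $\Rr_0\subset\Rr$ as follows. In the pole function of each factor $S^{\pm1}$ keep only the points with $|k|\le n$, and bound the pole orders at the ends, in the diagonal frames, by $n$. Define $\Rr_1$ by allowing also the point $k=n+1$ for each factor $S^{-1}$, and the poles of the diagonal entries. Then $\delta\Rr_0\subset\Rr_1$.

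For large $n$ the map $\delta:\Rr/\Rr_0\to\Rr/\Rr_1$ is bijective. On each tail of an orbit, and on each component at an end, one of the terms $T_\tau$, $1$ is bijective and the other is locally nilpotent relative to it, or else $\delta$ is diagonal with non-zero entries. So $\Rr_0\to\Rr_1$ computes the cohomology. The right side of (\ref{index}) is $\dim\Rr_1/\Rr_0$.\qed

If $M$ is irreducible and $r\ge2$, then $H^0(M\otimes N)=0$, so
\begin{align}
\dim H^1(M\otimes N)\le r\,d(N)+C(M).\label{dim}
\end{align}

For such $M$ consider a family $V_s$ with $y_i(s)=y_i+n_is$, $n_i\in\Z$. Call it {\it admissible} if the diagonal entries at the ends which are constant in $z$ are also constant in $s$. A family of sections is holomorphic if locally it becomes holomorphic in $(x,s)$ after multiplication by the polynomial which defines a truncated pole function.

\st{Lemma 3.} {\it In an admissible family, let $b_j(s)$ be holomorphic families of cocycles forming a basis of $H^1(V_{s_0})$. Near $s_0$, every holomorphic family of cocycles is cohomologous to $\sum c_j(s)b_j(s)$ with $c_j$ holomorphic, and the $b_j(s)$ form a basis for all $s$ outside a countable set. The same holds on a strip.}

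\pf The Cousin problem can be solved holomorphically in $s$. By admissibility, so can the equations at the ends. So any holomorphic family is cohomologous to one in $\Rr_1(s)$, for large $n$. The spaces $\Rr_0(s)$, $\Rr_1(s)$ form holomorphic vector bundles. The map $(c,g)\mapsto\sum c_jb_j+\delta g$ to $\Rr_1(s)$ is bijective at $s_0$, hence near $s_0$. The same $n$ serves in Lemma 2 for every $s$ at which no new congruence $y_i(s)\equiv y_j(s)$ modulo $\La$ occurs.\qed

\section{Trace formula and Riemann bilinear relation.}

Here we prove the two main properties of the period matrix. Put
$$Z(V,t)=\frac{\det(1-t\ph\,|\,H^1(V))}{\det(1-t\ph\,|\,H^0(V))}.$$

\st{Proposition 1.} {\it As power series in $t$,}
\begin{align}
Z(V,t)=\prod_\p\prod_{j\ge0}\det\bigl(1-t^{|\p|}\ep^{-j|\p|}F_\p(V)\bigr).\label{euler}
\end{align}

\pf The cohomology is computed by the Koszul complex $C^\bullet=(\M\to\M^2\to\M)$. The action of $\ph$ lifts to a chain map, whose entries are integer combinations of finitely many elements $g=T_\la\ph$.

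The classes of the elements $T_\la\ph^n$ under conjugation by $\La$ are indexed by $\La/(\ep^n-1)\La$. They correspond to the fixed points of $\ep^n$ in $\C/\La$. In the alternating sum of the diagonal entries of the $n$-th power of the chain map, each class has total coefficient $-1$. To see this, replace $\M$ by a character of $\La/(\ep^n-1)\La$. The Lefschetz number is $0$ for a non-trivial character. For the trivial one it is $2-\ep^n-\ep^{-n}$, which is minus the number of classes.

Take a large disc, which all our $g^{-1}$ map into a smaller one. Let $\mathcal B$ be the Bergman space of sections on this disc, with poles bounded by $P$ and allowed only at the finitely many points $p$ with $|p'|\le R$. We have $(gp)'=p'/\ep+\la'$, and each $U_g$ has finitely many poles in the disc. So for large $R$ the operators $g$ preserve $\mathcal B$, and a power of $\ph$ carries any given element of $C^i$ into the corresponding sum $\mathcal B^i$ of copies of $\mathcal B$.

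After the poles are cleared, a product $g=T_\la\ph^n$ of these operators is a composition with a contraction, followed by multiplication by a holomorphic matrix. It is of trace class. If $x$ is its fixed point, its trace is \cite{R}
$$\frac{\ep^{nP(x)}\tr U_g(x)}{1-\ep^{-n}} .$$

Let $\beta\ne0$ and $h\in C^i$. Any solution $f\in\mathcal B^i$ of $(\ph-\beta)f=h$ extends by this equation to an element of $C^i$. Hence the generalized $\beta$-eigenspaces in $\mathcal B^i$ and $C^i$ coincide. They form a finite-dimensional subcomplex, and $\ph-\beta$ is bijective on the quotient of $C^\bullet$ by it. Lidskii's theorem now gives
$$\tr(\ph^n|H^1)-\tr(\ph^n|H^0)=\sum_{\ep^nx\equiv x}\frac{\ep^{nP(x)}\tr U_g(x)}{1-\ep^{-n}} .$$
This is the logarithm of (\ref{euler}).\qed

Let $\Oo_\pm(V)$ be the germs of holomorphic sections at the two ends, and let $I_\pm(V)$ be their $\La$-invariants. For the trivial system $H^1(\La,\Oo_\pm)$ is spanned by the constant cocycle $\la\mapsto\la'$, which $\ph$ multiplies by $\ep$. By the diagonal form, in general $H^1(\La,\Oo_\pm(V))$ is $I_\pm(V)$ with $\ph$ multiplied by $\ep$, and the residue makes it dual to $I_\pm(V^\vee)$. The eigenvalues $\kappa$ of $\ph$ on $I_+\oplus I_-$ are the {\it end eigenvalues}. Those of $V^\vee$ are their inverses.

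Let $\widetilde H(V)$ be the kernel of the restriction of $H^1(V)$ to the two ends. It consists of the differentials without residues.

\st{Proposition 2.} {\it Let $N$ be reduced, $V=M\otimes N$, $V^\vee=M^\vee\otimes N^{-1}$, and $H^0(V)=H^0(V^\vee)=0$. Then
\begin{align}
Z(V,t)=\det(1-t\ph\,|\,\widetilde H(V))\prod_\kappa(1-\ep\kappa t),\label{par}
\end{align}
and there is a perfect pairing of $\widetilde H(V)$ with $\widetilde H(V^\vee)$ such that}
\begin{align}
\ph a\circ\ph b=\ep\,(a\circ b).\label{rbr}
\end{align}

\pf Suppose that a pair in $I_+(V^\vee)\oplus I_-(V^\vee)$ annihilates the image of $H^1(V)$. Then it annihilates all Laurent polynomials, so it is the expansion of a single Laurent polynomial. This polynomial is invariant, hence zero. So the restriction to the ends is onto, which gives (\ref{par}).

Let $\Omega$ be the union of the orbits $y_i+\La$, and let $\K$ be the meromorphic sections with poles in $\Omega$. An element of $\A$ consists of germs in $\Oo_+$ and $\Oo_-$, and of formal Laurent series at the points of $\Omega$, regular outside a discrete set. The group $\Gamma$ acts on $\K\subset\A$. On both $T_1-1$ is onto, so we may compute with $\delta$ on periodic elements. We claim that
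\begin{align}
\widetilde H(V)=\ker\bigl(H^1(\K)\to H^1(\A)\bigr).\label{adel}
\end{align}
Since orbits are dense in horizontal lines, $H^0(\K/\M)=0$. So $H^1(V)$ is the kernel of $H^1(\K)\to H^1(\K/\M)$, and this map factors through $H^1(\A)$. This gives one inclusion. For the other, let $a\in\Rr$. As $N$ is reduced, $P$ vanishes on one tail of each orbit. Solve $\delta f=a$ along the orbit by recursion, starting with a regular value far in the opposite tail. The solution has poles bounded by $P$ and is regular on both tails. This proves (\ref{adel}).

For the trivial system, $H^1(\A/\K)$ is spanned by the image of $H^1(\Oo_+)$. Indeed, principal parts on $\Omega$ and the constant at one end are removed by elements of $\K$, and regular series on $\Omega$ are coboundaries. The sum of the residues of $f\,dz/z$ identifies this space with $\C$, and $\ph$ acts on it by $\ep$. So the cup product
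$$H^0\bigl((\A/\K)(V)\bigr)\times H^1\bigl(\K(V^\vee)\bigr)\to\C$$
satisfies (\ref{rbr}). By (\ref{adel}), $\widetilde H(V)$ is the quotient of the first factor by the image of $H^0(\A)$, and this image annihilates $\widetilde H(V^\vee)$. This defines $a\circ b$.

A functional on $H^1(\K(V^\vee))$ is an invariant functional on rational sections. By partial fractions it is a sum of residues against formal series, which are invariant modulo a rational section. At the ends these series converge, by the proof of Lemma 2. So every functional comes from the first factor, and no $b\neq0$ is orthogonal to all $a$. Exchanging $V$ and $V^\vee$ shows that the dimensions are equal.\qed

\section{Determinant of the period matrix.}

In this section $M$ is an irreducible normalized Baxter system with $r\ge2$. Let $\Delta(N)$ be the class of $\det(\ph\,|\,H^1(M\otimes N))$ in $\C^*/\Qb^*$.

\st{Proposition 3.} {\it The function $\Delta$ takes finitely many values on the set of all twists.}

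\pf The group $\C^*/\Qb^*$ is uniquely divisible. So we may pass to a power of $\ep$ and extract a root. This defines $\Delta$ for arbitrary $y_i\in K$.

\smallskip\noindent
1. {\it In an admissible family with $y_i\in K$, the class $\Delta$ is the same for all $s\in K$.} We may assume that $\ep$ fixes every $y_i$ modulo $\La$. Let $g=T_\la\ph^n$ act on $s$. It gives an isomorphism $H^1(V_s)\to H^1(V_{gs})$. We apply $x\mapsto\ep^nx$, and on the factor $S(x-y_i(s))^{\pm1}$ we use the element
$$x\mapsto\ep^nx+(\ep^n-1)y_i-n_i\la$$
of $\Gamma$. These maps compose correctly and preserve holomorphic families, and $T_1$ acts trivially. If $gs=s$, we obtain the period matrix of $V_s$ for the unit $\ep^n$.

Choose differentials, rational in $z$ and $e(s)$, which are holomorphic families and form a basis at one point. By Lemma 3 their matrix relative to any local basis is holomorphic, and by connectedness it is not identically singular. So the determinants of our isomorphisms form a system of rank one in the variable $s$. Let $\kappa$ be its constant from Lemma 1. A meromorphic gauge transformation changes the value at a fixed point only by a power of $\ep$. Using a local basis we find $\Delta=\kappa$ at every $s\in K$.

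\smallskip\noindent
2. {\it If all diagonal entries of $V=M\otimes N$ have poles of order at least $2$ at $z=\infty$, then $\Delta(N\otimes S^{-1})=\Delta(N)$. If they all have zeros of order at least $2$ there, then $\Delta(N\otimes S)=\Delta(N)$.} The corresponding family $V_s=V\otimes S(x-s)^{\mp1}$ is admissible, and $\dim H^1(V_s)=\dim H^1(V)$ by (\ref{index}).

Fix a wide strip. For $\operatorname{Im}s\ll0$, multiplication by $\psi(x-s)^{\pm1}$ identifies $V_s$ with $V$ on this strip. This gives maps $H^1(V_s)\to H^1(V)$ which commute with the translations of $s$ and with $\ph$. By Lemma 3, on fixed representatives of a basis of $H^1(V)$ their matrix is holomorphic in $e(-s)$ near $0$, and equals $1$ at $0$. So the system of step 1 has a $\La$-invariant section at this end, with eigenvalue $\det(\ph|H^1(V))$. By the remark before Lemma 1, $\Delta(N)=\kappa$. By step 1, $\kappa$ is also the value at $s=0$.

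The reflection $x\mapsto-x$ gives the same statement at $z=0$, with $S(-x)\simeq\Theta\otimes S^{-1}$ in place of $S$.

\smallskip\noindent
3. {\it Removing a factor $S\otimes S^{-1}$ does not change $\Delta$.} It lowers $P$ by one on $\La$. By (\ref{euler}), $Z$ is divided by $\det(1-ctF_0(M))$ with $c$ algebraic. The leading coefficient of this factor is algebraic, since $M$ is normalized.

\smallskip
Now take any twist. By step 2 we may assume that the orders of its $L$ at both ends are bounded in terms of $M$. Then $j$ and $|Y|-|Y'|$ are bounded. Moving two points with $\Sigma Y-\Sigma Y'$ fixed does not change the diagonal entries, so it is admissible. By step 1 we can move all points but one to $0$, and the last one then lies in $G$. Step 3 leaves finitely many twists, up to algebraic constants.\qed

\section{Algebraicity.}

In this section we recover the multipliers of $M$ from the functions $Z(M\otimes N,t)$. It is essential that twists of degree $k/2$ suffice to isolate a prime of degree $k$.

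\st{Lemma 4.} {\it Let $\q$ be a prime with $|\q|=k\ge2$. On the set of divisors of degree $k$, the characteristic function of $\q$ is a linear combination, with algebraic coefficients, of the functions $D\mapsto N(D)$, where $N$ is a twist and $d(N)\le k/2$.}

\pf For $|D|=k$ consider the systems in the variable $y$
$$W=\bigotimes_{x\in D}S(x-y)\otimes\bigotimes_{x\in\q}S(x-y)^{-1},\qquad
X=\bigotimes_{x\in D}\Theta(x-y)\otimes\bigotimes_{x\in\q}\Theta(x-y)^{-1}.$$
Let $W^\vee$ be obtained from $W$ by exchanging $S$ and $S^{-1}$. All three are twists up to a gauge transformation.

The system $X$ has $L=e(\Sigma\q-\Sigma D)$. By reciprocity its multiplier at $a\in G$ is $X(a)=\Theta_a(D)/\Theta_a(\q)$. Put $\theta=X(0)$. If $\Sigma D\neq\Sigma\q$, the cohomology of $X$ vanishes, and Proposition 1 gives $\sum_aX(a)=0$. Otherwise $X$ has a global invariant section with eigenvalue $\theta$, and all $X(a)$ equal $\theta$. So
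$$\iota(D)=\frac1{|G|}\sum_{a\in G}X(a)/\theta$$
is the characteristic function of the condition $\Sigma D=\Sigma\q$.

Define $c_i$ and $\bar c_i$, equal to zero for $i<0$, by
$$\sum c_it^i=\frac{Z(W,t)}{(1-\ep t)(1-\ep\theta t)},\qquad
\sum\bar c_it^i=\frac{Z(W^\vee,t)}{(1-\ep t)(1-\ep t/\theta)} .$$
Choose $i+j=k-1$ with $i,j\le k/2$. We claim that
\begin{align}
\iota(D)\,\bigl(c_i\bar c_j-\ep\,c_{i-1}\bar c_{j-1}\bigr)=\frac{\ep^k-1}{\ep-1}\,\delta_{D,\q}.\label{delta}
\end{align}
We may assume $\iota(D)=1$. By (\ref{ends}) the end eigenvalues of $W$ are then $1$ and $\theta$.

Let $D\ne\q$. Since $\q$ is a prime of the same degree, $D$ and $\q$ are disjoint. So $W$ is reduced. It has orbits with $n(o)\ne0$, so neither $W$ nor $W^\vee$ has an invariant section, and $\dim H^1(W)=k$ by (\ref{index}). By Proposition 2 our two series are $\prod(1-\beta t)$ and $\prod(1-\ep t/\beta)$, over the $k-2$ eigenvalues $\beta$ on $\widetilde H(W)$. Hence $\bar c_j=\ep^jc_{k-2-j}/c_{k-2}$, and the bracket in (\ref{delta}) vanishes.

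Let $D=\q$. Then $W$ and $W^\vee$ are the trivial system, with simple poles allowed over $\q$. Modulo $t^k$ their $Z$ equals that of the trivial system, which is $(1-\ep t)/(1-t)$. So $c_i=\bar c_i=(\ep^{i+1}-1)/(\ep-1)$ for $i<k$, and (\ref{delta}) follows.

Now expand (\ref{euler}) for $W$ and use reciprocity. As a function of $D$, the number $c_i$ is an algebraic combination of the $(S_Y\otimes\Theta^l)(D)$ with $l\ge0$ and $|Y|+l\le i$. Likewise $\bar c_j$ is a combination of the $(S_{Y'}^{-1}\otimes\Theta^{-l'})(D)$ with $l'\ge0$ and $|Y'|+l'\le j$. For the product of two such twists, $L$ is a ratio of polynomials of degrees at most $i$ and $j$. The factors $\Theta_a\otimes\Theta^{-1}$ coming from $\iota$ do not change the degree.\qed

\st{Theorem 1.} {\it Let $M$ be an irreducible normalized Baxter system of rank $2$ or $3$. Then the eigenvalues of all multipliers $F_\p(M)$ are algebraic. So are the eigenvalues of the period matrix of every tensor product of copies of $M$ and $M^\vee$.}

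\pf Suppose that some $F_\p$ has a transcendental eigenvalue $\alpha$. Choose a non-archimedean absolute value $\|\cdot\|$ on $\C$ which is trivial on $\Qb$ and has $\|\alpha\|>1$. Let $R_k\ge1$ be the maximum of $\|\beta\|^{\pm1/|\p|}$ over the eigenvalues $\beta$ of all $F_\p(M)$ with $|\p|\le k$. The sequence $R_k$ is non-decreasing and eventually greater than $1$. By (\ref{euler}), for every twist $N$,
\begin{align}
\bigl\|[t^i]\,Z(M\otimes N,t)\bigr\|\le R_i^{\,i},\qquad
\bigl\|[t^i]\,Z(M^\vee\otimes N,t)\bigr\|\le R_i^{\,i}.\label{triv}
\end{align}

The end eigenvalues of all $M\otimes N$ fall into finitely many classes modulo $\Qb^*$. Indeed, $I_\pm\ne0$ leaves finitely many possibilities for the order of $N$ at that end and for its leading coefficient modulo $q^{\Z}$, and these determine $N$ near the end up to an algebraic constant. For a representative $\kappa$ of each class, $\ep\kappa$ and $\ep/\kappa$ are inverse roots of fixed polynomials of the form (\ref{triv}), by (\ref{par}). So there is $k_0$ such that $\|\kappa\|^{\pm1}\le R_{k_0}$ for all end eigenvalues.

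Let $V=M\otimes N$, and let $V_0$ be obtained by cancelling the common part of $Y$ and $Y'$. By (\ref{euler}) and Proposition 2,
$$\det(1-t\ph^{-1}|H^1(V))=\frac{Z(V_0^\vee,t/\ep)}{\prod_\kappa(1-t/\kappa)}\ \prod\det\bigl(1-c\,t^{|\p|}F_\p(M)^{-1}\bigr).$$
The last product runs over the cancelled primes, and the numbers $c$ are algebraic. So the coefficient of $t^i$ has absolute value at most $R_{\max(i,k_0)}^{\,i}$.

Put $m=\dim H^1(V)$. The coefficient of $t^k$ in $Z(V,t)$ is $\pm\det(\ph|H^1(V))$ times the coefficient of $t^{m-k}$ above, and is zero if $k>m$. By Proposition 3 the determinants have bounded absolute value. If $d(N)\le k/2$, then (\ref{dim}) and $r\le3$ give $m-k\le k/2+C$. Thus for large $k$
$$\bigl\|[t^k]\,Z(M\otimes N,t)\bigr\|\le C'R_{k-1}^{\,k/2+C}\qquad\text{if } d(N)\le k/2 .$$

By (\ref{euler}) this coefficient equals $\sum_{|D|=k}A(D)N(D)$, where $A$ does not depend on $N$, and $A(\q)=-\tr F_\q/(1-\ep^{-k})$ for a prime $\q$. Lemma 4, applied to $M$ and to $M^\vee$, gives
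$$\|\tr F_\q^{\pm1}\|\le C'R_{k-1}^{\,k/2+C}<R_{k-1}^{\,k}$$
for all primes of large degree $k$. Since $r\le3$ and $\det F_\q$ is algebraic, the eigenvalues of $F_\q^{\pm1}$ are also smaller than $R_{k-1}^k$. Therefore $R_k$ is eventually equal to a constant $R>1$, which is attained at only finitely many primes.

Replacing $M$ by $M^\vee$ if necessary, we may assume that some eigenvalue has $\|\beta\|=R^{|\p|}$. Take $c$ with $\|c\|=R$, and put $z_c(t)=Z(M,t/c)$. By (\ref{euler}),
$$z_c(t)=z_c(t/\ep)\prod_\p\det\bigl(1-(t/c)^{|\p|}F_\p\bigr).$$
All coefficients here are integral, so we may pass to the residue field. There $z_c(t)$ and $z_c(t/\ep)$ become non-zero polynomials of the same degree, while the product becomes a polynomial of positive degree. This contradiction proves the first statement.

For a tensor product $V$, the series $Z(V,t)$ now has algebraic coefficients. A non-zero invariant entire section vanishes nowhere, so the eigenvalues on $H^0(V)$ are eigenvalues of $F_0(V)$. Hence $\det(1-t\ph|H^1(V))$ has algebraic coefficients.\qed

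\section{Harper's equation.}

In this section we show that renormalization leads from (\ref{harper}) to a Baxter system, and that the scaling factor is an eigenvalue of a period matrix. The renormalization is the monodromization of Buslaev and Fedotov \cite{BF}, written in terms of commuting pairs as in \cite{AK,KK}.

\st{Theorem 2.} {\it Let $\tau$ be a real quadratic irrational, and let $E$ be a point of the spectrum of (\ref{harper}) with $\N(E)\in K$. There is an algebraic number $\mu\ge\ep$ such that}
$$\lim_{\eta\to+0}\frac{\log\bigl(\N(E+\eta)-\N(E-\eta)\bigr)}{\log\eta}=\frac{\log\ep}{\log\mu}.$$

The statement does not change if $\ep$ is replaced by a power, and we shall do this several times.

By a {\it cocycle} we now mean entire unimodular $2\times2$ matrices $U_\la(x)$, $\la\in\La$, real for real $x$, with $U_{\la+\nu}(x)=U_\la(x+\nu)U_\nu(x)$. It is given with a lift, for real $x$, to the universal cover of $SL_2(\R)$. Equivalence is by entire real unimodular gauge transformations. The group $\operatorname{Hom}(\La,2\pi\Z)$ acts by changing the lift. Renormalization is the map
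$$(\ph U)_\la(x)=U_{\la/\ep}(x/\ep).$$
For $\la=m+k\tau$ write $k(\la)=k=(\la-\la')/(\tau-\tau')$. The rotation number $\rho(U)$ is the limit of the angle of $U_\la(0)$ divided by $k(\la)$, as $k(\la)\to+\infty$ with $\la$ bounded. It is gauge invariant, and $\rho(\ph U)=\ep\rho(U)$. For Harper's equation $\rho=\pi(1-\N(E))$.

We say hyperbolic for uniformly hyperbolic, and write $R(\theta)$ for the rotation by $\theta$. The following facts are standard. Hyperbolicity is an open condition. The function $\rho$ is continuous, and is locally constant near a hyperbolic cocycle. A non-hyperbolic cocycle has a non-zero vector with bounded orbit. Harper's cocycle is hyperbolic exactly off the spectrum \cite{J}. Finally, if replacing $U_\tau$ by $R(\theta)U_\tau$ leaves $\rho$ unchanged for all small $\theta$, then $U$ is hyperbolic (\cite{ABD}, Proposition C.1).

Call a cocycle {\it critical} if over $\C$ it is holomorphically equivalent to $\Theta\oplus\Theta^{-1}$ near $z=\infty$, but not on the whole plane. Renormalization permutes the critical cocycles.

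A critical cocycle has no invariant meromorphic line. Indeed, near an end the slope of such a line in the diagonal frame satisfies $f(qz)=z^{\pm2}f(z)$, and averaging $\log|f|$ over a circle gives $f\equiv0$ or $\infty$. So the line is equivalent to $\Theta^{\pm1}$, and its complex conjugate to $\Theta^{\mp1}$. The two lines meet on a discrete $\La$-invariant set, that is, nowhere. They would split the cocycle on the whole plane.

We now list the critical cocycles. For real $u,E,h$ with $|u|<1$ and $h^2+u^2E^2=(1+u^2)^2$ put
\begin{align}
L(x)=\frac1{1-u^2}\begin{pmatrix}E-2\cos2\pi x&-h-2u\sin2\pi x\\ h-2u\sin2\pi x&u^2(E+2\cos2\pi x)\end{pmatrix}.\label{nf}
\end{align}
Harper's equation is the case $u=0$, $h=1$. The chart $\X_k$, $k\in\Z$, consists of the cocycles
$$U_1=R(-k\pi),\qquad U_\tau=L(x+k\tau/2).$$
Its coordinates are $u$ and $\omega=\arg(E+ih)\in\R$, where $\omega$ also fixes the lift of $L$. The points $u=0$, $\omega\in\pi\Z$ are missing. Near them $L_{11}$ is large and the other entries are bounded, so the cocycles are hyperbolic.

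For $u>0$ put $v=(1-u)/(1+u)$, $H_u=\operatorname{diag}(u^{-1},u)$ and $uE+ih=(1+u^2)e^{2i\theta}$. Then
\begin{align}
L(x)=H_u^{1/2}R(\theta+\pi x)H_v^{-1}R(\theta-\pi x)H_u^{1/2}.\label{fact}
\end{align}
Changing the sign of $u$ amounts to changing the sign of $x$. The gauge transformation $H_v^{1/2}R(\theta-\pi x-\pi/2)H_u^{1/2}$ carries the point $(u,\theta)$ of $\X_k$ to the point $(-v,\theta-\pi\tau/2)$ of $\X_{k+1}$. Gluing the charts in this way we obtain a surface $\X$. With the missing points added it is a plane, fibred over a line, with $\omega$ running along the fibres. Changes of lift act by $k\mapsto k+2$ and $\omega\mapsto\omega+2\pi$.

\st{Lemma 5.} {\it The points of $\X$ correspond bijectively to the classes of critical cocycles. Renormalization is a homeomorphism of $\X$, and locally the gauge transformation back to the form (\ref{nf}) can be chosen continuously.}

\pf Take a cocycle equivalent to $\Theta\oplus\Theta^{-1}$ near $\infty$. The diagonal frame there is unique up to constants. Together with its conjugate at $0$, it extends the bundle of $T_1$-invariant sections to a canonical real bundle $\mathcal E=\Oo(a)\oplus\Oo(-a)$ on the sphere. The map $T_\tau$ has simple poles at the ends.

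Let $a>0$. The cocycle is then not globally diagonal, so $\Oo(a)$ is not invariant, and the component $\Oo(a)\to\Oo(2-a)$ of $T_\tau$ is non-zero. Hence $a=1$, and this component is an isomorphism. Take a real nowhere vanishing section $f$ of $\Oo(1)$ over $\C^*$, of the form $z^{1/2}$ times a rational section. The frame $(T_\tau f,\pm f)$ has constant determinant, and in it $L$ is a companion matrix. The condition at $\infty$ shows that we are in an odd chart with $u=0$. Conversely, for $k=1$ and $u=0$ the proportional sections $(z^{\pm1/2},0)$ show that $a>0$.

Let $a=0$. In a real trivialization, which is unique up to $SL_2(\R)$,
$$L=C+A\cos2\pi x+B\sin2\pi x,\qquad \tr A=-2,\quad\tr B=0 .$$
The condition $\det L=1$ says that $A,B,C$ are orthogonal for the quadratic form $\det$, that $\det A=\det B$, and that $\det A+\det C=1$. If $\det A>0$, the complement of $A,B$ is negative definite. Then $\det A\ge1$, while projecting the unit matrix gives $1\le1/\det A$. So $C=0$ and $A=-1$, which is the globally diagonal case.

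Otherwise we conjugate $A$ to $\operatorname{diag}(-2,2u^2)/(1-u^2)$. The relations then show that $L_{12}(x)/L_{21}(-x)$ is a negative constant. A unique diagonal conjugation makes it $-1$, and we obtain (\ref{nf}). Conversely, (\ref{nf}) has the required form at $\infty$, with $a=0$. Translation of $x$ by $\tau$ is an equivalence, so the lift of $U_1$ selects one chart among those of a given parity. This proves the bijection.

The diagonal frames depend analytically on the point of a chart. So the bundles $\mathcal E$ of the renormalized cocycles form an analytic family. A trivial bundle stays trivial, with analytically varying trivialization, and the normalization above is continuous. At a point with $a=1$ we argue in the same way, using antiperiodic sections and $x+\tau/2$ in place of $x$. The same applies to $\ph^{-1}$.\qed

Let $M_0\in\X_0$ be Harper's cocycle at the energy $E$ of Theorem 2, and let $\rho_0=\rho(M_0)$. Passing to a power, we have $(\ep-1)\rho_0\in2\pi\La$. Composing $\ph$ with a change of lift we get a map $\hat\ph$ with
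\begin{align}
\rho(\hat\ph U)-\rho_0=\ep\,(\rho(U)-\rho_0).\label{rho}
\end{align}

\st{Lemma 6.} {\it After $\ep$ is replaced by $\ep^2$, the sequence $M_n=\hat\ph^nM_0$ converges to a non-hyperbolic fixed point $M$.}

\pf Count the missing points as hyperbolic. By (\ref{fact}), $\rho$ increases from $-\infty$ to $\infty$ along each fibre. The set $\rho=\rho_0$ meets a fibre in a point, or in an interval with hyperbolic interior. For $u\neq0$ this follows from \cite{ABD}, and for $u=0$ from \cite{J}. The ends of these intervals are not hyperbolic. They depend continuously on the fibre, since $\rho$ is continuous and interior points persist.

So the boundaries of the sets $\rho>\rho_0$ and $\rho<\rho_0$ are continuous graphs over the base line. By (\ref{rho}) both are invariant. One of them contains $M_0$.

The non-hyperbolic set is compact modulo changes of lift. So $M_n$ is obtained from a point of a fixed compact set by some $\chi_n\in\operatorname{Hom}(\La,2\pi\Z)$. This changes $\rho$ by $\chi_n(\tau)-\tau\chi_n(1)$, which is therefore bounded. Hence $\chi_n$ differs from a map $\la\mapsto c_n\la$ by a bounded homomorphism. Renormalization replaces $\chi(\la)$ by $\chi(\la/\ep)$, so $c_{n+1}=c_n/\ep+O(1)$. Thus the orbit is bounded. On our graph $\hat\ph^2$ is an increasing homeomorphism of a line, and its bounded orbits converge.\qed

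The equivalence between $M$ and $\ph M$ is an entire unimodular matrix $U_\ph$. In an algebraic trivialization of $\mathcal E$ over $\C^*$, it makes $M$ an irreducible normalized Baxter system. So Theorem 1 applies to $M$.

\medskip\noindent{\it Proof of Theorem 2.}
Call a real traceless matrix $X$ positive if $\det(v,Xv)>0$ for all $v\ne0$. Order the universal cover of $SL_2(\R)$ by its action on angles. This order is preserved by products.

From two consecutive convergents of $\tau$ take a basis $\la_1>0>\la_2$ of $\La$ with $k(\la_i)>0$ and $\la_i'<0$. After passing to a power of $\ep$, we have $\la_i/\ep=\sum_jn_{ij}\la_j$ with all $n_{ij}>0$. The leading eigenvalue of $(n_{ij})$ is $\ep$. Write each $\la_i/\ep$ as a word in $\la_1,\la_2$. Take a long interval $J=[-l,l]$ such that the paths of these words, started in $J/\ep$, stay inside $J$.

Renormalization, followed by the gauge transformation used at $M_n$, extends to a map $\mathcal T_n$ on arbitrary pairs of functions $(U_{\la_1},U_{\la_2})$ on $J$: we multiply along the words. This map preserves the order. Iterating the words shows that $\rho$ is monotone for the same order. Let $\mathcal T$ be the derivative of the limiting map at $M$, acting on $a_i=M_{\la_i}^{-1}\dot M_{\la_i}$. Each $(\mathcal Ta)_i$ is a sum of conjugates of the $a_j$ along a path. The variations of cocycles are $1$-cocycles with values in the traceless part of $M\otimes M^\vee$, and on them $\mathcal T$ is the map $\ph$ of Definition 5.

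\smallskip\noindent
1. {\it A positive eigenvector.} On the real $1$-cocycles which are bounded and holomorphic in a large disc around $J$, the operator $\mathcal T$ is compact. It preserves the cone of pairs which are non-negative on $J$, and also the interior of this cone. The interior contains the variation $U_\tau\mapsto R(\theta)U_\tau$. By the Krein--Rutman theorem there is $a\ne0$ in the cone with $\mathcal Ta=\mu a$, $\mu>0$. By this equation $a$ is entire and $a_1,a_2\not\equiv0$.

Suppose that $a_i(x)$ has a null vector for some $x\in J$. Since $\mathcal T^na=\mu^na$, its images are null vectors along arbitrarily long paths of distinct points of $J$. So $\det a_j\equiv0$, and the kernels $\ell_j$ are meromorphic lines. For every two-letter word $jj'$ which occurs unboundedly often, $M_{\la_j}$ maps $\ell_j$ to $\ell_{j'}$ identically. The ratio of the letter frequencies is irrational, so this holds for $12$, for $21$, and for one of $11$, $22$. Then $\ell_1=\ell_2$ is an invariant line, which is impossible. Thus $a$ is positive on $J$. Minkowski's inequality gives
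$$\mu\min_J\sqrt{\det a_i}\ \ge\ \sum_jn_{ij}\min_J\sqrt{\det a_j},$$
so $\mu\ge\ep$.

\smallskip\noindent
2. {\it The number $\mu$ is algebraic.} By Theorem 1 it suffices to show that $a$ is not exact. If it were, there would be a continuous family of real quadratic forms $Q_x$ with
$$Q_{x+\la_i}(M_{\la_i}(x)v)-Q_x(v)\ge c|v|^2,\qquad x\in J,\quad c>0 .$$
Since $M$ is not hyperbolic, there is a bounded orbit $v_n\neq0$, $n\in\Z$, over a path in $J$ with steps $\la_1,\la_2$. The inequality gives $\sum|v_n|^2<\infty$. So the strictly increasing sequence $Q(v_n)$ tends to $0$ in both directions, which is absurd.

\smallskip\noindent
3. {\it The exponent.} Fix $0<\nu<\mu-1$. By Lemmas 5 and 6 and Taylor's formula, there are a small $s_0>0$ and a large $n_0$ with the following property. For $|s|\le s_0$ and $n\ge n_0$, the pair $\mathcal T_n(M_ne^{sa})$ lies between $M_{n+1}e^{s(\mu-\nu)a}$ and $M_{n+1}e^{s(\mu+\nu)a}$.

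Let $V_n(\eta)$ be the result of applying $\mathcal T_0,\dots,\mathcal T_{n-1}$ to Harper's cocycle at the energy $E-\eta$. By (\ref{rho}),
\begin{align}
\rho(V_n(\eta))-\rho(V_n(-\eta))=\pi\ep^n\bigl(\N(E+\eta)-\N(E-\eta)\bigr).\label{last}
\end{align}
A product of two or more consecutive Harper matrices has positive logarithmic derivative in $\eta$. So for small $|\eta|$ the pair $V_{n_0}(\eta)$ lies between $M_{n_0}e^{c\eta a}$ and $M_{n_0}e^{C\eta a}$, where $0<c<C$. We now iterate, with $\eta>0$ small.

Take the last $n$ with $C\eta(\mu+\nu)^{n-n_0}\le s_0$. Both $V_n(\pm\eta)$ lie between $M_ne^{-s_0a}$ and $M_ne^{s_0a}$. So they lie between the cocycles obtained from $M$ by multiplying $U_\tau$ by $R(\pm2\pi)$, and (\ref{last}) is at most $4\pi$.

Take instead the first $n$ with $c\eta(\mu-\nu)^{n-n_0}>s_0$. Then $V_n(\eta)\ge M_ne^{s_0a}$ and $V_n(-\eta)\le M_ne^{-s_0a}$. For a fixed small $\theta>0$ and all large $n$, these pairs lie above and below the cocycles obtained from $M$ by multiplying $U_\tau$ by $R(\theta)$ and $R(-\theta)$. As $M$ is not hyperbolic, (\ref{last}) is at least a positive constant.

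We have obtained
$$c'\,\eta^{\log\ep/\log(\mu-\nu)}\le\N(E+\eta)-\N(E-\eta)\le C'\,\eta^{\log\ep/\log(\mu+\nu)},$$
and $\nu$ is arbitrarily small.\qed

\end{document}
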